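# The finiteness number of Zygmund spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth of the number of points needed in the finiteness principle for the Zygmund space $Z_m(\mathbb R^n)$, $m\ge3$. Its binary logarithm is asymptotic to $n^{2m-3}/\big((2m-3)(m-1)!\,(m-3)!\big)$ as $n\to\infty$. In particular, the bound $2^{\dim\mathcal P}$, which holds for all the spaces $C^{k,\omega}(\mathbb R^n)$, fails for Zygmund spaces, even on sets of bounded cardinality.

## 1. Introduction

Fix an integer $m\ge2$, and write $\|x\|$ for the maximum norm in $\mathbb R^n$. The Zygmund space $Z_m(\mathbb R^n)$ consists of the continuous functions with finite norm
$$\|F\|_{Z_m}:=\sup_x|F(x)|+\sup_{x,\,h\ne0}\frac{|\Delta^m_hF(x)|}{\|h\|^{m-1}},$$
where $\Delta_h^m$ is the $m$-th difference with step $h$. The extension problem of Whitney [W] asks which functions on a closed set are restrictions of functions from a given space. We study how many points must be examined at a time in order to decide this.

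**Definition 1.1.** The *finiteness number* $N(m,n)$ is the least $N$ for which there is a constant $\gamma$ with the following property. Let $S\subset\mathbb R^n$ be closed and let $f:S\to\mathbb R$. If the restriction of $f$ to each subset of at most $N$ points has an extension of $Z_m$-norm at most $1$, then $f$ has an extension of $Z_m$-norm at most $\gamma$.

Shvartsman [S1] proved that $N(2,n)=3\cdot2^{n-1}$. On the line $m+1$ points suffice, by the work of Jonsson [J]. For the spaces $C^{k,\omega}(\mathbb R^n)$, a finiteness number exists by theorems of Brudnyi and Shvartsman [BS] for $k=1$ and of Fefferman [F1, F2] for all $k$. Bierstone and Milman [BM] and Shvartsman [S3] showed that it is at most $2^{\dim\mathcal P_k}$. Here $\mathcal P_k$ is the space of polynomials of degree at most $k$ on $\mathbb R^n$.

In [S4, Problem 1.2] Shvartsman asked whether Zygmund spaces of higher order have a finiteness number. In Section 5 of that paper he sought a higher-order analog of the *weak finiteness property* behind the bound $2^{\dim\mathcal P_k}$. In that property $\gamma$ may depend on $\operatorname{card}S$. Our main result shows that the true number is much larger than this analogy suggests.

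**Theorem 1.2.** *For every $m\ge3$ and $n\ge1$ the number $N(m,n)$ is finite. For fixed $m$ and $n\to\infty$,*
$$\log_2N(m,n)=\frac{n^{2m-3}}{(2m-3)\,(m-1)!\,(m-3)!}+O(n^{2m-4}).$$

The corresponding logarithm for $C^{m-1,\omega}(\mathbb R^n)$ is $O(n^{m-1})$. Theorem 1.2 also covers the spaces $C^k\Lambda^l_\omega(\mathbb R^n)$ of [S4] with $\omega(t)=t^j$, where $0<j<l$ is an integer and $k+j\ge2$. Indeed, these spaces coincide with $Z_{k+j+1}(\mathbb R^n)$.

From now on $m\ge3$, and
$$L:=m-1,\qquad \mathcal P:=\mathcal P_L,\qquad D:=\dim\mathcal P .$$
Theorem 1.2 is the combination of two explicit estimates.

**Theorem 1.3.** *Let $n\ge m+1$. Put*
$$d_b:=\max\Big\{0,\binom{b+L-3}{L}-2L-2\Big\},\qquad \log_2H_0:=\sum_{b=4}^{n-1}\binom{b-4}{L-2}d_b .$$
*There are positive constants $c$ and $N_1$, depending only on $m,n$, such that for every $\varepsilon>0$ some function $f$ on a set of at most $N_1$ points has the following two properties.*

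*(i) Its restriction to any subset of fewer than $H_0$ points has an extension of $Z_m$-norm at most $\varepsilon$.*

*(ii) Every extension of $f$ has $Z_m$-norm at least $c$.*

*In particular, $N(m,n)\ge H_0$.*

**Theorem 1.4.** *For all $n\ge1$,*
$$\log_2N(m,n)\le\sum_{t=1}^{n+2}\binom{t+L-3}{L-2}\left(\binom{t+L-1}{L}+3+2\log_2D\right).$$

Both sums equal $n^{2L-1}/\big((2L-1)L!\,(L-2)!\big)+O(n^{2L-2})$, which gives Theorem 1.2. By Theorem 1.3, for each $m\ge3$ the weak finiteness property with $2^{D}$ points is false when $n$ is large. For example, $N(3,11)\ge2^{80}$, while $D=78$.

The reason for this growth is that a homogeneous polynomial of degree $L$ can be cut off near a point at arbitrarily small cost in $Z_m$. Hence a very small set gives almost no information about the leading coefficients of approximating polynomials. An extremal configuration for these coefficients can therefore be compressed until it acts as a single derivative of order $L-1$. Each of roughly $n^{L-1}$ such derivatives allows roughly $n^L$ leading coefficients to be used again.

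Several ideas come from earlier work. Lipschitz selection of leading coefficients goes back to [S1], and the hyperbolic metric on cubes is that of [S4]. Lemma 3.3 is a variant of the doubling behind the sharpness examples for Lipschitz selections, see [S2]. The scheme of Section 4, with Helly's theorem, a stopping time and an induction, is Fefferman's [F1]; see also [FIL]. The use of ideals and translation-invariant complements follows Carruth, Frei-Pearson, Israel and Klartag [CFIK].

## 2. Zygmund functions and local polynomial approximations

Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $m$ and $n$. We write $Q=Q(x_Q,r_Q)$ for the closed cube $\{\|x-x_Q\|\le r_Q\}$, and $\lambda Q$ for $Q(x_Q,\lambda r_Q)$. We put
$$Q_0:=Q(0,1),\qquad \ell(Q,R):=1+|\ln(r_Q/r_R)|,\qquad \ell(Q):=\ell(Q,Q_0).$$

Let $\mathcal H_j$ be the space of homogeneous polynomials of degree $j$. We give $\mathcal P$ the scalar product $\sum_\alpha\partial^\alpha P(0)\,\partial^\alpha P'(0)/\alpha!$ and the corresponding norm $|P|$. Multiplication by $x_a$ is then adjoint to $\partial_a$. The *components of $P$ at $x_Q$* are the $P^{(j)}\in\mathcal H_j$ with $P(x_Q+x)=\sum_jP^{(j)}(x)$. The component $P^{(L)}$ does not depend on $x_Q$.

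For a continuous function $F$ on $\mathbb R^n$ put
$$|F|_Q:=r_Q^{-L}\sup_Q|F|,\qquad [F]:=\sup_Q\inf_{P\in\mathcal P}|F-P|_Q,\qquad \|F\|_Q:=[F]+|F|_Q .$$
By the Whitney–Brudnyi inequality [Br], $\|F\|_{Z_m}$ is equivalent to $\sup|F|+[F]$.

The following facts are standard; compare [S4, Sections 2 and 3]. Part (a) is obtained by summing Markov's inequality along a chain of doubling cubes. The other parts follow from (a) and Taylor's formula.

**Lemma 2.1.** *Let $Q\subset\lambda R$. The constants below may depend on $\lambda$.*

*(a) Suppose that $[F]$, $|F-P_1|_Q$ and $|F-P_2|_R$ are at most $1$, where $P_1,P_2\in\mathcal P$. Then the components of $P=P_1-P_2$ at $x_Q$ satisfy*
$$|P^{(j)}|\le Cr_R^{L-j}\quad(j<L),\qquad |P^{(L)}|\le C\ell(Q,R).$$

*(b) If $r_Q\ge r_R/\lambda$, then the norms $\|\cdot\|_Q$ and $\|\cdot\|_R$ are equivalent.*

*(c) The $C^{L-1,1/2}(Q_0)$-norm of $F$ is at most $C\|F\|_{Q_0}$.*

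*(d) If $\theta$ is supported in $\lambda Q$ and $|\nabla^j\theta|\le\lambda r_Q^{-j}$ for $0\le j\le m$, then $\|\theta F\|_Q\le C\|F\|_Q$.*

**Lemma 2.2.** *Let $A:\mathbb R\to\mathcal H_L$ be smooth, with derivatives of orders $1,\dots,m$ bounded by $\delta$. Then $G(x):=A(\ln|x|)(x)$ satisfies $[G]\le C\delta$. Here $|x|$ is the Euclidean norm.*

*Proof.* The derivatives of order $m$ of a polynomial in $\mathcal H_L$ vanish, so $|\nabla^mG(x)|\le C\delta/|x|$. If $\|x_Q\|\ge2r_Q$, approximate $G$ on $Q$ by its Taylor polynomial. Otherwise approximate it by $A(\ln r_Q)$. The error is then at most $C\delta|x|^L\big|\ln(|x|/r_Q)\big|\le C\delta r_Q^L$. $\Box$

## 3. Lipschitz selections on the line and the lower bound

Let $n\ge L+2$. Consider the subsets $\beta\subset\{4,\dots,n\}$ with $L-1$ elements. We write $\beta<\beta'$ if the largest element of their symmetric difference lies in $\beta'$. We also regard $\beta$ as a multi-index with entries $0$ and $1$. Put $e_\beta:=\sum_{a\in\beta}e_a$, where $(e_a)$ is the standard basis, and
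$$X_\beta:=\{x\in\mathbb R^n:\ x^{\beta'}=0\ \text{ for all }\beta'>\beta\}.$$
This set is invariant under dilations and under translations along the $x_1$-axis. It contains the coordinate subspaces with index sets $\{1,\dots,\max\beta-1\}$ and $\{1,2,3\}\cup\beta$.

**Definition 3.1.** A *$(\beta,H,\varepsilon)$-probe* consists of a finite set $S\subset X_\beta\cap Q(0,\varepsilon)$, a choice of $H$ *key points* in $S$, and a linear combination $\mu$ of evaluations at points of $S$, such that:

- **(P1)** $|\mu(F)-\partial^\beta F(0)|\le\varepsilon\|F\|_{Q_0}$ for all $F$;
- **(P2)** for every key point $p$ there is $G$ with $\|G\|_{Q_0}\le\varepsilon$ and $G=x^\beta$ on $S\setminus\{p\}$.

We say that $\beta$ *has weight $H$* if such probes exist for all $\varepsilon>0$, with $\operatorname{card}S$ bounded independently of $\varepsilon$.

Every $\beta$ has weight $1$. Indeed, take for $\mu$ the mixed difference quotient for $\partial^\beta F(0)$ with a small step. Then (P1) follows from Lemma 2.1(c). The monomial $x^\beta$ vanishes at all nodes but one, and we take this node as the key point.

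**Proposition 3.2.** *If $\beta$ has weight $H$ and $b:=\max\beta<n$, then its successor $\beta^+$ has weight $2^{d_b}H$.*

We first prove a lemma on Lipschitz selections. Let $U$ be a finite-dimensional Euclidean space. A *system* is a finite family $(t_z,\xi_z,\mu_z)$ with distinct $t_z\in\mathbb R$, functionals $\xi_z\in U^*$, and real numbers $\mu_z\ne0$. For a family of numbers $g=(g_z)$ put $\|g\|:=\sum|\mu_zg_z|$. We call the system *$\delta$-rigid* if:

- **(R1)** $\big|\sum_z\mu_z\xi_z(A(t_z))\big|\le\operatorname{Lip}A$ for every $A:\mathbb R\to U$;
- **(R2)** for every index $z_0$ and every $g$ there is $A$ with $\operatorname{Lip}A\le\delta\|g\|$ and $\xi_z(A(t_z))=g_z$ for all $z\ne z_0$.

**Lemma 3.3.** *Consider a $\delta$-rigid system, $0<\delta\le1$, and an index $w$. Let $\xi'$ be sufficiently close to $\xi_w$ and lie outside $\operatorname{span}\{\xi_z\}$. Replace $\xi_w$ by $\xi'$. Then two copies of the resulting list of functionals are the functionals of a $15\delta$-rigid system.*

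*Proof.* Solve (R2) for the coordinate vectors and extend linearly. This gives solutions $A_{z_0}g$ which are linear in $g$. They satisfy $|A_{z_0}g|\le B\|g\|$ on the smallest interval $I$ containing all $t_z$, for some $B>0$.

Fix $T>0$ so that $\operatorname{dist}(I,I+T)\ge B/\delta$. Give the first copy the times $t_z$ and the coefficients $\mu_z/3$. Give the second the times $t_z+T$ and the coefficients $-\mu_z/3$. Below, $o(1)$ refers to $\xi'\to\xi_w$.

The new sum in (R1) is at most $\frac13\big(2+T|\mu_w||\xi'-\xi_w|\big)\operatorname{Lip}A$. This proves (R1).

To prove (R2), let $g,g'$ be the data on the two copies, and put $\Sigma:=\|g\|+\|g'\|$. By symmetry, assume that the omitted index $z_0$ is in the first copy. Put
$$A'':=A_wg',\qquad a:=g'_w-\xi'(A''(t_w)).$$
By (R1) for the original system, $|\mu_w(g'_w-\xi_w(A''(t_w)))|\le2\|g'\|$. Hence $|\mu_wa|\le3\|g'\|$.

Choose $v\in U$ annihilated by all the original $\xi_z$ and satisfying $\xi'(v)=a$. Let $\tilde g$ be $g$ with $g_w$ replaced by $g_w-a$, so that $\|\tilde g\|\le3\Sigma$. Put $A':=A_{z_0}\tilde g$. If $z_0\ne w$, then $\xi'(A'(t_w))=\tilde g_w+o(1)\Sigma$. We remove this error by adding to $A'$ a tent function supported near $t_w$, with Lipschitz constant $o(1)\Sigma$.

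Let $A$ equal $A'+v$ on $I$ and $A''(\cdot-T)+v$ on $I+T$. Let it be affine between these intervals and constant beyond them. Then $A$ has the required values and $\operatorname{Lip}A\le5\delta\Sigma$. The new norm of the data is $\Sigma/3$. $\Box$

*Proof of Proposition 3.2.* We choose in turn a small $\delta$, a system, a large $\tau$, a small $s$, and a small $\varepsilon'$.

**Step 1: a rigid system.** Put $b^+:=\max\beta^+$ and $V:=\operatorname{span}\{e_2,\dots,e_{b-1}\}$. By the definition of the order, $v:=e_3+e_{\beta^+}-e_{b^+}$ lies in $V$.

Let $U\subset\mathcal H_L$ be spanned by $x_1x^\beta$ and the monomials not containing $x_1$. Let $\pi:\mathcal H_L\to U$ delete all other monomials. For $A\in U$, let $u(A)$ be the coefficient of $x_1x^\beta$. For $y$ with $y_1=0$, put $\operatorname{ev}_y(A):=A(y)$.

Consider the $2L+2$ points
$$e_2+je_\beta,\qquad e_2+jv,\qquad j=1,\dots,L+1 .$$
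They lie on two lines through $e_2$. Polynomials of degree at most $L$ on two crossing lines form a space of dimension $2L+1$, so their evaluations satisfy a unique linear relation. All its coefficients are nonzero, since each of the two groups expresses $\operatorname{ev}_{e_2}$ by Lagrange's formula.

Put $y_0:=e_2+e_\beta$ and $y_*:=e_2+v$. Replace $\operatorname{ev}_{y_0}$ in the list by the two functionals $u$ and $u+\operatorname{ev}_{y_0}$. We obtain $2L+3$ linearly dependent functionals, any $2L+2$ of which are independent. Take arbitrary distinct times, and take for the $\mu_z$ a small multiple of the coefficients of the relation. Then (R1) holds, and (R2) holds with constant functions $A$. So this system is $15^{-d_b}\delta$-rigid.

Apply Lemma 3.3 $d_b$ times. Each time replace some $\operatorname{ev}_y$, $y\in V\setminus\{y_*\}$, by $\operatorname{ev}_{y'}$ with a nearby generic $y'\in V$. This is possible because the evaluations at points of $V$ span a space of dimension $\binom{b+L-3}{L}$, while each step raises the dimension of the span by one.

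The result is a $\delta$-rigid system with $(2L+3)2^{d_b}$ members. Exactly $2^{d_b}$ of its functionals equal $u$. The others are $u+\operatorname{ev}_{y_0}$ or $\operatorname{ev}_y$ with $y\in X_\beta$. Fix an index $*$ with $\xi_*=\operatorname{ev}_{y_*}$.

**Step 2: a functional which measures $\partial^{\beta^+}F(0)$.** Let $T_aF$ be the Taylor polynomial of $F$ at $a$ of degree $L-1$. Define
$$\lambda_zF:=\begin{cases}(F-T_0F)(y),&\xi_z=\operatorname{ev}_y,\\ \partial^\beta F(e_1)-\partial^\beta F(0),&\xi_z=u,\\ (F-T_{e_1}F)(e_1+y_0)+\partial^\beta F(e_1)-\partial^\beta F(0),&\xi_z=u+\operatorname{ev}_{y_0}.\end{cases}$$
Then $\lambda_zP=\xi_z(\pi P^{(L)})$ for $P\in\mathcal P$. In the third line the derivative $\partial^\beta F(e_1)$ cancels, because $y_0^\beta=1$.

Put
$$r_z:=se^{\tau t_z},\qquad \sigma:=\tau/\sqrt\delta,\qquad \eta:=\sigma r_*/\mu_*,\qquad y^\eta:=y_*+\eta e_{b^+}\in X_{\beta^+}.$$
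In the single functional $\lambda_*$, replace $y_*$ by $y^\eta$. Now define
$$\Lambda F:=\sum_z\mu_zr_z^{-L}\lambda_z\big(F(r_z\,\cdot)\big).$$
We claim that if $\tau$ is large and then $s$ is small, then
$$|\Lambda F|\le C\tau\|F\|_{Q_0}.\tag{3.1}$$

Choose $P_z\in\mathcal P$ with $|F-P_z|_{Q(0,r_z)}\le[F]$. By Lemma 2.1,
$$\Lambda F=\sum_z\mu_z\xi_z(\pi P_z^{(L)})+O\big([F]\big)+O\big(|\eta|\,|\ln r_*|\,\|F\|_{Q_0}\big),$$
where the implied constants depend on the system but not on $\tau$ or $s$. Also
$$|P_z^{(L)}-P_{z'}^{(L)}|\le C(1+\tau|t_z-t_{z'}|)[F].$$
Thus for large $\tau$ the map $t_z\mapsto\pi P_z^{(L)}$ has Lipschitz constant at most $C\tau[F]$. Extend it piecewise linearly and apply (R1). Since $\eta\ln r_*\to0$ as $s\to0$, we obtain (3.1).

Put $\mu^0(F):=\partial^{\beta^+}F(0)+\Lambda F/\sigma$. By (3.1),
$$|\mu^0(F)-\partial^{\beta^+}F(0)|\le C\sqrt\delta\,\|F\|_{Q_0}.\tag{3.2}$$
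The coefficient of $\partial^{\beta^+}F(0)$ in $\Lambda F$ is $-\mu_*\eta/r_*=-\sigma$. So this derivative does not occur in $\mu^0$. Hence $\mu^0$ is a combination of:

- the value at $p_*:=r_*y^\eta$ and values at points of $X_\beta$;
- derivatives $\partial^\alpha F$ at $0$ and at the *anchors* $a_z:=r_ze_1$, where $\xi_z\in\{u,\,u+\operatorname{ev}_{y_0}\}$.

In these derivatives $|\alpha|\le L-1$, and $\alpha$ is none of the $\beta'>\beta$. At an anchor with $\xi_z=u$ only $\alpha=\beta$ occurs. At the other anchors $\alpha=\beta$ does not occur.

**Step 3: small functions.** Let $\xi_{z_0}=u$. Apply (R2) with $g_*=1/\mu_*$ and all other $g_z=0$. Keeping the values $A(t_z)$, modify the solution so that it is smooth, compactly supported, constant near each $t_z$, and $\operatorname{Lip}A\le2\delta$. Put
$$G(x):=\sigma A\big(\tau^{-1}\ln(|x|/s)\big)(x).$$
For large $\tau$, Lemma 2.2 gives $[G]\le C\sigma\delta/\tau=C\sqrt\delta$. For small $s$ the support of $G$ lies in $\frac12Q_0$, so $\|G\|_{Q_0}\le C\sqrt\delta$ by Lemma 2.1(b).

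The function $G$ vanishes near $0$. If $\tau$ is large, it equals the polynomial $A_z:=\sigma A(t_z)$ near every nonzero point used by the $z$-th term of $\Lambda$. Hence $G$ vanishes at all the points of $X_\beta$ in the first item above. Moreover,
$$G(p_*)=r_*^L\sigma\big(1/\mu_*+O(\eta)\big),\qquad p_*^{\beta^+}=r_*^{L-1}\eta=r_*^L\sigma/\mu_* .$$
After multiplying $A$ by a number close to $1$, we have $G(p_*)=p_*^{\beta^+}$.

Near an anchor,
$$G(x)=u(A_z)\,r_z\,x^\beta+A_z(x-a_z).$$
Subtract from $G$ the function $\psi(\ln|x-a_z|)\,A_z(x-a_z)$. Here $\psi$ is smooth, equals $1$ near $-\infty$, and vanishes to the right of a large negative number. If $\psi$ varies slowly enough, Lemma 2.2 shows that the subtracted function has arbitrarily small norm. Its support is arbitrarily small as well.

We may therefore assume that $G=u(A_z)r_zx^\beta$ on a small cube $B_z$ centered at each anchor. Note that $u(A_z)=0$ when $\xi_z=u$ and $z\ne z_0$. There are finitely many indices $z_0$, so the same cubes $B_z$ serve for all of them.

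**Step 4: replacing derivatives by values.** At each anchor with $\xi_z=u$, replace $\partial^\beta F(a_z)$ in $\mu^0$ by a $(\beta,H,\varepsilon')$-probe translated to $a_z$. Replace every other derivative $\partial^\alpha F(a)$ by the corresponding difference quotient with step $\varepsilon'$. The nodes of this quotient differ from $a$ only in the coordinates occurring in $\alpha$. So they lie in $X_\beta$, and $x^\beta$ vanishes at them if $\alpha\ne\beta$.

Let $\mu$ be the resulting functional and $S\subset X_{\beta^+}$ the set of all points used. For small $\varepsilon'$, (3.2) holds for $\mu$ with a larger $C$. As key points take all $2^{d_b}H$ key points of the translated probes.

Let $p$ be a key point of the probe at $a_{z_0}$, and take $G$ from Step 3. For small $\varepsilon'$ it vanishes on $S$, except at $p_*$ and on this probe. On the probe it is a fixed multiple of $x^\beta$. Subtract the same multiple of the translated function from (P2), multiplied by a fixed cutoff supported in $B_{z_0}$ and equal to $1$ near $a_{z_0}$. The norm of this correction tends to $0$ with $\varepsilon'$.

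The corrected function has norm at most $C\sqrt\delta$. It equals $p_*^{\beta^+}$ at $p_*$ and vanishes on $S\setminus\{p,p_*\}$. Since $x^{\beta^+}$ vanishes on $X_\beta$, this is (P2) for $\beta^+$. Finally, $S$ shrinks to $0$ as $s,\varepsilon'\to0$, and $\operatorname{card}S$ is bounded independently of all the parameters. $\Box$

*Proof of Theorem 1.3.* There are $\binom{b-4}{L-2}$ sets $\beta$ with $\max\beta=b$. By Proposition 3.2, the first $\beta$ with $\max\beta=n$ has weight $H_0$. Take a $(\beta,H_0,\varepsilon)$-probe and put $f:=x^\beta|_S$.

A subset of fewer than $H_0$ points misses a key point. By (P2) and Lemma 2.1(d), the restriction of $f$ to it has an extension of norm at most $C\varepsilon$. If $F$ extends $f$, then by (P1) and Lemma 2.1(c),
$$1-C\varepsilon\le\mu(x^\beta)=\mu(F)\le C\|F\|_{Z_m}.$$
Since $\varepsilon$ is arbitrary, the theorem follows. $\Box$

## 4. Lipschitz selections on the space of cubes and the upper bound

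We use three known results.

1. For cubes $Q\ne Q'$ put
$$\rho(Q,Q'):=\ln\frac{r_Q+r_{Q'}+\|x_Q-x_{Q'}\|}{\min\{r_Q,r_{Q'}\}},$$
and put $\rho(Q,Q):=0$. Then $\rho$ is a metric [S4, Remark 4.4].

2. (Fefferman and Shvartsman [FS, Theorem 1.1].) Assign a nonempty compact convex subset of $\mathbb R^q$ to each point of a metric space. Suppose that on every subset of at most $2^q$ points there is a selection with Lipschitz constant at most $\lambda$. Then there is a selection on the whole space with Lipschitz constant at most $\gamma(q)\lambda$.

3. (A case of Macaulay's theorem [BH, Theorem 4.2.10].) If a subspace $J\subset\mathcal H_{L-1}$ has codimension at most $\binom{t+L-2}{L-1}$, then $\sum_ax_aJ$ has codimension at most $\binom{t+L-1}{L}$ in $\mathcal H_L$.

Let $E$ be a finite set and $g:E\to\mathbb R$. For $1\le k\le\infty$ put
$$\|g\|_{Q,k}:=\max_{S\subset E\cap Q,\ \operatorname{card}S\le k}\ \inf\{\|G\|_Q:\ G=g\text{ on }S\}.$$
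Let $M_k(E,Q)$ be the least $M\ge 0$ such that $\|g\|_{Q,\infty}\le M\|g\|_{Q,k}$ for all $g$. It is finite, and it is invariant under simultaneous translations and dilations of $E$ and $Q$. We also apply $\|\cdot\|_{Q,k}$ to polynomials, restricted to $E$.

Fix a free ultrafilter on $\mathbb N$. Limits in $i$, and the phrase "almost all $i$", refer to it. Given a sequence $(E_i,Q_i)$, rescale each $Q_i$ to $Q_0$ and define the linear space
$$Y_k(E_i,Q_i):=\{p\in\mathcal P_{L-1}:\ \lim_i\|p\|_{Q_0,k}=0\},$$
where the $i$-th seminorm is computed on the rescaled set $E_i$. The *defect* of a subspace $Y\subset\mathcal P_{L-1}$ is
$$h(Y):=\sum_{j=0}^{L-1}\dim\big(\mathcal P_j/(Y\cap\mathcal P_j)\big)\le\binom{n+L}{L-1}.$$

For $h\ge1$ put $q(h):=\binom{t+L-1}{L}$, where $t$ is the least positive integer with $h\le\binom{t+L-2}{L-1}$. Define
$$k_0:=1,\qquad k_h:=(2^{q(h)+1}D+1)(D+1)\,k_{h-1}.$$

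**Proposition 4.1.** *If $Y_{k_h}(E_i,Q_i)$ has defect at most $h$, then $\lim_iM_{k_h}(E_i,Q_i)<\infty$.*

The proof uses two lemmas.

**Lemma 4.2.** *Let $E\subset Q_0$, let $\mathcal Q$ be a family of at most $\nu$ cubes, and let $k\ge(\nu D+1)k'$. If $\|g\|_{Q_0,k}<1$, then there are polynomials $P_Q\in\mathcal P$, $Q\in\mathcal Q$, with the following property. For each $S\subset E$ with $\operatorname{card}S\le k'$ there is a function $G^S$ such that*
$$G^S=g\text{ on }S,\qquad\|G^S\|_{Q_0}\le1,\qquad|G^S-P_Q|_Q\le1\quad(Q\in\mathcal Q).$$

*Proof.* For fixed $S$, the admissible tuples $(P_Q)$ form a convex set in a space of dimension at most $\nu D$. Any $\nu D+1$ of these sets meet, because the union of the corresponding sets $S$ has at most $k$ points. Apply Helly's theorem. $\Box$

Suppose in addition that the cubes of $\mathcal Q$ lie in $\lambda Q_0$. Let $Y\subset\mathcal P_{L-1}$ be a subspace with $\|y\|_{Q_0,k}<\varepsilon$ for all $y$ in an orthonormal basis. Apply Lemma 4.2 to this basis, extend linearly, and put $\phi^S(y):=y-G^S(y)$. We obtain linear maps $\phi^S$ and $\Psi_Q:Y\to\mathcal P$ with
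$$\phi^S(y)=0\text{ on }S,\qquad\|\phi^S(y)-\Psi_Qy\|_Q\le C\varepsilon|y|.\tag{4.1}$$
In particular, $\|\Psi_Qy\|_{Q,k'}$ and $\|\Psi_Qy\|_{3Q,k'}$ are at most $C\varepsilon|y|$. By Lemma 2.1(a), the components at $x_Q$ satisfy
$$|(\Psi_Qy-y)^{(j)}|\le C\varepsilon|y|\quad(j<L),\qquad|(\Psi_Qy)^{(L)}|\le C\varepsilon\ell(Q)|y|.\tag{4.2}$$

**Lemma 4.3.** *Let $Q_i\subset\lambda R_i$, $E_i\cap Q_i\subset R_i$ and $k\ge(D+1)k'$. Then for $0\le j<L$,*
$$\dim\big(Y_{k'}(E_i,Q_i)\cap\mathcal P_j\big)\ge\dim\big(Y_k(E_i,R_i)\cap\mathcal P_j\big).$$

*Proof.* We may assume that $E_i\subset R_i=Q_0$. Construct $\Psi_Q$ for $Y=Y_k(E_i,Q_0)$ and the single cube $Q=Q_i$, with $\varepsilon=\varepsilon_i\to0$.

Let $y\in Y\cap\mathcal P_j$. By (4.2), $|\Psi_Qy|_Q\ge cr_Q^{j-L}|y|$ for almost all $i$. The part of $\Psi_Qy$ of degree greater than $j$ has $|\cdot|_Q$-norm at most $C\varepsilon r_Q^{j+1-L}\ell(Q)|y|$. Both this quantity and $\|\Psi_Qy\|_{Q,k'}$ are at most $C\varepsilon|\Psi_Qy|_Q$.

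Hence, after rescaling $Q_i$ to $Q_0$, the spaces $\Psi_{Q_i}(Y\cap\mathcal P_j)$ converge to a subspace of $Y_{k'}(E_i,Q_i)\cap\mathcal P_j$ of the same dimension. $\Box$

*Proof of Proposition 4.1.* We use induction on $h$. We may assume that $E_i\subset Q_i=Q_0$. Put $Y:=Y_{k_h}(E_i,Q_0)$. If $h=0$, then $1\in Y$. Since $\|1\|_{Q_0,1}\ge1$ when $E_i\ne\emptyset$, almost all $E_i$ are empty, and the claim holds.

Let $h\ge1$, and suppose that $M_i:=M_{k_h}(E_i,Q_0)\to\infty$. Put $k':=(D+1)k_{h-1}$. Call a dyadic cube $Q$ with $r_Q\le1$ *hard* (for the index $i$) if
$$M_{k_{h-1}}(E_i,R)>\sqrt{M_i}\quad\text{for some cube }R\subset3Q .$$
For almost all $i$ this forces $3Q$ to contain two points of $E_i$. So there are finitely many hard cubes, and they lie in $5Q_0$. Every ancestor of a hard cube with radius at most $1$ is hard.

In this proof constants may depend on $Y$, but not on $i$. Estimates are asserted for almost all $i$, and $\varepsilon=\varepsilon_i\to0$ is as in (4.1).

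**Step 1: a translation-invariant complement.** For $j<L$, let $J_j\subset\mathcal H_j$ consist of the degree $j$ parts of the elements of $Y\cap\mathcal P_j$. Put $J_L:=\sum_ax_aJ_{L-1}$. By Lemma 2.1(d), $x_a(Y\cap\mathcal P_{L-2})\subset Y$. Hence $x_aJ_j\subset J_{j+1}$ for all $j<L$.

Let $W_j$ be the orthogonal complement of $J_j$ in $\mathcal H_j$, and put $W:=W_0\oplus\dots\oplus W_L$. Then $W$ is invariant under differentiation, and therefore under translations. It is also invariant under dilations. Since $\dim W_{L-1}\le h(Y)\le h$, Macaulay's theorem gives
$$\dim W_L\le q(h).\tag{4.3}$$

Let $Q$ be hard and $r:=r_Q$. Let $\Psi_Q$ satisfy (4.1) and (4.2). Place the origin at $x_Q$, and let $\Pi$ be the orthogonal projection onto $J_0\oplus\dots\oplus J_{L-1}$. The restriction of $\Pi$ to $Y$ is a block triangular isomorphism, whose inverse is bounded uniformly in $x_Q$. By (4.2), $\Pi\Psi_Q$ differs from it by $O(\varepsilon)$ and so is invertible.

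For $p\in J_j$, $j<L$, put $y:=(\Pi\Psi_Q)^{-1}p$ and
$$\Phi_p:=\Psi_Qy,\qquad\phi^S_p:=\phi^S(y).$$
The vector $y$ is within $C\varepsilon|p|$ of an element of $Y\cap\mathcal P_j$ with degree $j$ part $p$. Therefore
$$\Phi_p=p+w_p+v_p,\qquad w_p\in W\cap\mathcal P_{j-1},\tag{4.4}$$
where $\mathcal P_{-1}:=\{0\}$ and $v_p$ has only components of degree at least $j$. Those of degree less than $L$ lie in $W$ and have norm at most $C\varepsilon|p|$. Also $|v_p^{(L)}|\le C\varepsilon\ell(Q)|p|$. In particular,
$$|v_p|_Q\le C\varepsilon r^{j-L}|p|,\qquad\|\Phi_p\|_{3Q,k'}\le C\varepsilon|p|.\tag{4.5}$$

**Step 2: on hard cubes the leading coefficients control the others.** We claim that for every hard $Q$,
$$|P|_Q\le C\big(\|P\|_{3Q,k'}+|P^{(L)}|\big),\qquad P\in W.\tag{4.6}$$

Suppose not. Then there are hard cubes $Q_i$ and $P_i\in W$ with $|P_i|_{Q_i}=1$ for which the sum in parentheses tends to $0$. Rescaling and passing to the limit, we find that $Y':=Y_{k'}(E_i,3Q_i)$ contains a nonzero element of $W$.

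Choose $R_i\subset3Q_i$ as in the definition of a hard cube. By the induction hypothesis, $Y_{k_{h-1}}(E_i,R_i)$ has defect at least $h$. Lemma 4.3, applied twice, gives
$$h\le h\big(Y_{k_{h-1}}(E_i,R_i)\big)\le h(Y')\le h(Y)\le h,$$
and also $\dim(Y'\cap\mathcal P_j)\ge\dim(Y\cap\mathcal P_j)$ for each $j$. Hence these dimensions are equal for each $j$.

We show by induction on $j$ that $Y'\cap W\cap\mathcal P_j=\{0\}$. Assume this for $j-1$. Let $l\le j$ and $p\in J_l$, and construct $\Phi_p$ for the single cube $Q_i$. By (4.4) and (4.5), rescaling $3Q_i$ to $Q_0$ turns a multiple of $\Phi_p$ into a polynomial
$$p+\tilde w_i+o(1),\qquad\tilde w_i\in W\cap\mathcal P_{l-1},$$
whose $\|\cdot\|_{Q_0,k'}$-seminorm tends to $0$.

The $\tilde w_i$ are bounded. Otherwise $\lim\tilde w_i/|\tilde w_i|$ would be a nonzero element of $Y'\cap W\cap\mathcal P_{j-1}$. Thus $p+\lim\tilde w_i\in Y'$. It follows that $\Pi$ maps $Y'\cap\mathcal P_j$ onto $J_0\oplus\dots\oplus J_j$. These spaces have equal dimensions, so the map is injective. This completes the induction on $j$. The case $j=L-1$ gives a contradiction, which proves (4.6).

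Apply (4.6) to $w_p=\Phi_p-p-v_p$. We obtain
$$|w_p|_Q\le Cr^{j-L}|p|,\qquad p\in J_j,\ j<L.\tag{4.7}$$

**Step 3: selections on $2^{q(h)}$ cubes.** Fix $f:E_i\to\mathbb R$ with $\|f\|_{Q_0,k_h}<1$. We claim that for any family of at most $\nu:=2^{q(h)}$ hard cubes there are $P_Q\in W$ such that
$$\|f-P_Q\|_{9Q,k'}\le C,\qquad|P_Q^{(L)}|\le C\ell(Q),\qquad|P_Q^{(L)}-P_{Q'}^{(L)}|\le C\rho(Q,Q').\tag{4.8}$$

We first arrange the cubes in a tree. Consider a family of at least two of them, and let $\Delta$ be the diameter of its union. The family splits into two nonempty parts such that
$$r_Q+r_{Q'}+\|x_Q-x_{Q'}\|\ge\Delta/(2\nu)$$
whenever $Q,Q'$ are in different parts. Otherwise chains of close cubes would make the diameter less than $\Delta$.

Splitting repeatedly, we obtain a binary tree with at most $2\nu-1$ vertices, whose leaves are the given cubes. Label each inner vertex by an ancestor of one of its cubes, with the largest dyadic radius not exceeding $\min\{1,\Delta\}$. All labels are hard. Add a root labelled $Q_0$, and identify vertices with their labels.

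Write $Q\preceq R$ if $Q$ is $R$ or one of its descendants in this tree. Then $r_Q\le r_R$ and $9Q\subset CR$. The sum of the quantities $\ell(\cdot,\cdot)$ over the edges joining two leaves $Q,Q'$ is at most $C\rho(Q,Q')$. Over the edges joining $Q$ to the root it is at most $C\ell(Q)$.

Apply Lemma 4.2 once to $f$ and once to each basis vector of $Y$, with $\mathcal Q$ the family of all vertices other than the root. The definition of $k_h$ permits this. Below, $S$ and $S'$ range over subsets of $E_i$ with at most $k'$ points.

Descending the tree, we construct for each vertex $R$ a polynomial $P_R\in W$ and functions $F^S_R$ such that $\|F_R^S-P_R\|_R\le C$ and
$$F^S_R=f\ \text{ on }S\cap9Q',\qquad|F^S_R-F^{S'}_R|_{Q'}\le C\qquad\text{for all }Q'\preceq R.\tag{4.9}$$
We shall also have
$$|P_Q^{(L)}-P_R^{(L)}|\le C\ell(Q,R)\quad\text{when $Q$ is a child of $R$}.\tag{4.10}$$
These properties imply (4.8). The constants may grow from one generation to the next, which is harmless since the depth is at most $2\nu$.

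At the root take $P_R=0$ and the functions given by Lemma 4.2 for $f$. Now let $Q$ be a child of $R$. Put $r:=r_Q$ and place the origin at $x_Q$. By (4.9) there is one polynomial $P$ with $\|F_R^S-P\|_Q\le C$ for all $S$. Let $\pi_j$ be its orthogonal projection onto $J_j$. Apply Lemma 2.1(a) to $P-P_R$. Since $P_R\in W$, we get
$$|\pi_j|\le Cr_R^{L-j}\quad(j<L),\qquad|\pi_L|+|P^{(L)}-P_R^{(L)}|\le C\ell(Q,R).\tag{4.11}$$

We shall remove these projections by subtracting functions which vanish on $S$. Step 1 provides $\Phi_p$ and $\phi_p^S$ for $p\in J_j$, $j<L$. For $p\in J_L$ write $p=\sum_ax_ab_a$, where the $b_a\in J_{L-1}$ are fixed linear functions of $p$. Put $\Phi_b^-:=\Phi_b-\Phi_b^{(L)}$ and
$$\Phi_p:=\sum_ax_a\Phi^-_{b_a},\qquad\phi^S_p:=\Phi_p+\theta\sum_ax_a\big(\phi^S_{b_a}-\Phi^-_{b_a}\big).$$
Here $\theta$ is a cutoff as in Lemma 2.1(d), equal to $1$ on $9Q'$ for all $Q'\preceq Q$. Then $\phi^S_p$ vanishes on each $S\cap9Q'$. By (4.1), (4.2) and Lemma 2.1(d), for $p\in J_L$,
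$$\|\phi^S_p-\Phi_p\|_Q\le C\varepsilon r\ell(Q)|p|,\qquad|\phi_p^S-\phi_p^{S'}|_{Q'}\le C\varepsilon r|p|.\tag{4.12}$$
For $p\in J_j$, $j<L$, both left sides are at most $C\varepsilon|p|$, by (4.1). Finally, (4.4) and (4.7) give, for $p\in J_L$,
$$|\Phi_p^{(L)}-p|\le C\varepsilon|p|,\qquad|\Phi_p^{(j)}|\le Cr^{L-j}|p|\quad(j<L).$$

We seek $c_j\in J_j$ such that $P_Q:=P-\sum_{j\le L}\Phi_{c_j}$ lies in $W$. This is the linear system
$$c_j=\pi_j+B_jc_L\quad(j<L),\qquad c_L=\pi_L+B_Lc_L+\sum_{j<L}B'_jc_j,$$
in which $\|B_j\|\le Cr^{L-j}$ for $j<L$, $\|B_L\|\le C\varepsilon$ and $\|B_j'\|\le C\varepsilon\ell(Q)$. We use the elementary inequalities
$$r\ell(Q)^2\le C,\qquad r_R\ell(Q)\le C\ell(Q,R),\qquad r\ell(Q,R)\le Cr_R .$$
Substitute the first equations into the last. The operator acting on $c_L$ on the right side then has norm at most $C\varepsilon$. So the system is solvable, and (4.11) gives
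$$|c_L|\le C\ell(Q,R),\qquad|c_j|\le Cr_R\quad(j<L).$$

Put $F_Q^S:=F_R^S-\sum_j\phi^S_{c_j}$. Since $\ell(Q,R)\le\ell(Q)$, (4.12) gives $\|F_Q^S-P_Q\|_Q\le C$ and (4.9) for $Q$. Moreover,
$$|P_Q^{(L)}-P^{(L)}|\le C\big(|c_L|+r_R\ell(Q)\big)\le C\ell(Q,R).$$
With (4.11) this gives (4.10). The claim is proved.

**Step 4: a selection on all hard cubes.** For a hard cube $Q$, consider the set of $P\in W$ satisfying the first two inequalities in (4.8). It is nonempty, closed and convex, and it is bounded by (4.6). So its image under $P\mapsto P^{(L)}$ is a nonempty compact convex subset of $W_L$.

By (4.3), Step 3 and the theorem of Fefferman and Shvartsman, we can choose $P_Q\in W$ for *all* hard cubes so that (4.8) holds with a larger $C$. (If $W_L=\{0\}$, any choice will do.)

Let $\mathcal G$ consist of the hard cubes and all dyadic cubes of radius greater than $1$. For the latter put $P_Q:=0$. Then
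$$|P_Q-P_{Q'}|_Q\le C\qquad\text{if }Q,Q'\in\mathcal G,\ \ Q\cap Q'\ne\emptyset,\ \ r_Q\le r_{Q'}\le2r_Q.\tag{4.13}$$
Indeed, if both cubes are hard, then $3Q\subset9Q'$. So $\|P_Q-P_{Q'}\|_{3Q,k'}\le C$, and (4.6) and (4.8) apply. If only $Q$ is hard, then $r_Q=1$ and $\|f\|_{3Q,k'}\le C$, and the same argument works.

**Step 5: patching.** Write $Q^+$ for the dyadic parent of $Q$. Let $\mathcal W$ be the family of dyadic cubes $Q\notin\mathcal G$ with $Q^+\in\mathcal G$. These cubes tile $\mathbb R^n$.

Touching cubes of $\mathcal W$ have radii within a factor $2$. Indeed, if $Q'$ touches $Q$ and $r_{Q'}\le r_Q/4$, then $3Q'^+\subset3Q$, so $Q$ would be hard. Let $(\theta_Q)$ be a Whitney partition of unity for $\mathcal W$, with $\theta_Q$ supported in $\frac98Q$.

For $Q\in\mathcal W$ we have $\|f-P_{Q^+}\|_{2Q,k'}\le C$, and $Q$ is not hard. So there is $G_Q$, equal to $f-P_{Q^+}$ on $E_i\cap2Q$, with $\|G_Q\|_Q\le C\sqrt{M_i}$. The function
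$$F:=\sum_{Q\in\mathcal W}\theta_Q\,(P_{Q^+}+G_Q)$$
extends $f$. Let us estimate its best polynomial approximation on a cube $B=Q(x,s)$, where $x\in Q\in\mathcal W$.

Suppose that $s\le r_Q/10$. Only $Q$ and the cubes touching it contribute on $B$. By (4.13), the derivatives of order $m$ of $\sum\theta_{Q'}P_{Q'^+}$ are at most $C/r_Q$ on $B$. Also $[\theta_{Q'}G_{Q'}]\le C\sqrt{M_i}$ by Lemma 2.1(d). Hence $\inf_P|F-P|_B\le C\sqrt{M_i}$.

Suppose that $s>r_Q/10$. Then every contributing cube $Q'$ has $r_{Q'}\le20s$. Let $R\in\mathcal G$ be an ancestor of $Q$ with $100s\le r_R\le200s$. The ancestor of $Q'$ of the same radius meets $R$. Summing (4.13) along the ancestors of $Q'$ gives $|P_{Q'^+}-P_R|\le Cs^L$ on $2Q'$. Also $|G_{Q'}|\le C\sqrt{M_i}\,s^L$ there. Hence $|F-P_R|_B\le C\sqrt{M_i}$.

For $B=Q_0$ the second case applies, with $P_R=0$. Thus $\|F\|_{Q_0}\le C\sqrt{M_i}$. Since $f$ was arbitrary, $M_i\le C\sqrt{M_i}$ for almost all $i$. This contradicts $M_i\to\infty$. $\Box$

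*Proof of Theorem 1.4.* Let $h=\binom{n+L}{L-1}$ and $N:=k_h$. Every sequence satisfies the hypothesis of Proposition 4.1. Hence $M_N(E,Q)\le C$ for all finite sets $E$ and all cubes $Q$.

Let $f:S\to\mathbb R$ satisfy the hypothesis of Definition 1.1 with this $N$, and let $E\subset S$ be finite. On every cube $Q$ of radius $1$ we obtain $\|f|_E\|_{Q,\infty}\le C$. A partition of unity at unit scale, together with Lemma 2.1(d), gives an extension of $f|_E$ with $Z_m$-norm at most $C$. Closed balls of $Z_m(\mathbb R^n)$ are compact for locally uniform convergence. So some function in the ball of radius $C$ agrees with $f$ on all of $S$. Thus $N(m,n)\le k_h$.

It remains to count. For $1\le j\le h$ we have $k_j\le2^{q(j)+3}D^2k_{j-1}$. The parameter $t$ in the definition of $q(j)$ runs from $1$ to $n+2$, and it takes each value for exactly $\binom{t+L-3}{L-2}$ indices $j$. Taking logarithms gives the stated bound. $\Box$

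The two bounds differ in their lower-order terms, and we do not determine the exact value of $N(m,n)$, even for $m=3$. Both proofs use the fact that exactly one degree, namely $L$, is neutral under dilations. For a general majorant $\omega$ several degrees may be neutral on different ranges of scales, and that case is not treated here.
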